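# Failure of classification for the critical fractional p-Laplace equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The positive finite-energy solutions of the critical equation $(-\Delta_p)^s u=u^{p_s^*-1}$ in $\mathbb R^n$ are unique up to translation and dilation when $p=2$ and when $s=1$. We prove that this classification fails in general. For every $n\ge1$ and every fixed value of $sp\in(0,n)$, the number of positive radial solutions with distinct energies tends to infinity with $p$. We also disprove, for every $p\neq2$, the formula conjectured by Brasco, Mosconi and Squassina for the extremals of the fractional Sobolev inequality. For large $p$ we determine the asymptotics of the sharp constant and show that the values of an extremal concentrate on a geometric progression.

## 1. Introduction

Alberico, Cianchi, Pick and Slavíková found the optimal targets of fractional Orlicz–Sobolev embeddings, both among rearrangement-invariant spaces [1] and among Campanato spaces [2]. These results determine the inequalities up to multiplicative constants. Best constants and extremal functions are unknown already for the basic embedding with Young function $t^p$, which is the subject of this paper.

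Let $n\ge1$, $0<s<1$, $p>1$ and $sp<n$. Put
$$\sigma=sp,\qquad \theta=\frac\sigma n,\qquad q=\frac{p}{1-\theta},\qquad [u]^p=\iint\frac{|u(x)-u(y)|^p}{|x-y|^{n+\sigma}}\,dx\,dy .$$
Let $\mathcal D=\{u\in L^q(\mathbb R^n):[u]<\infty\}$, and let $S>0$ be the best constant in
$$S\|u\|_q^p\le [u]^p,\qquad u\in\mathcal D. \tag{1}$$
Let $A=(-\Delta_p)^s:\mathcal D\to\mathcal D^*$ be the differential of $\frac1p[u]^p$. The Euler–Lagrange equation of (1) is
$$Au=u^{q-1},\qquad u\in\mathcal D,\quad u>0. \tag{2}$$
Both the equation and the energy $[u]^p$ are invariant under translations and under the dilations $u\mapsto r^{n/q}u(r\,\cdot)$. Define
$$J(u)=\Big(\frac{[u]^p}{S\|u\|_q^p}\Big)^{1/\theta}\ge1 .$$
A solution of (2) satisfies $[u]^p=\|u\|_q^q=S^{1/\theta}J(u)$. So $J$ measures its energy in units of the ground-state energy.

### Previous results

For $p=2$, Lieb [14] found the extremals of (1). Chen, Li and Ou [8] and Li [13] proved that every solution of (2) is an extremal.

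For the local inequality, corresponding to $s=1$, the extremals are those of Aubin and Talenti. Again every positive finite-energy solution is an extremal. This is due to Caffarelli, Gidas and Spruck [7] for $p=2$. For all $1<p<n$ it follows from work of Damascelli, Merchán, Montoro and Sciunzi [9], Vétois [19] and Sciunzi [17].

For $0<s<1$ and $p\ne2$, Brasco, Mosconi and Squassina [4] proved that extremals exist, are radially monotone, and decay like $|x|^{-(n-\sigma)/(p-1)}$. They conjectured that, up to symmetries and constant factors, the extremal is
$$U(x)=\big(1+|x|^{p'}\big)^{-(n-\sigma)/p},\qquad p'=\frac p{p-1}. \tag{3}$$
This formula is correct both for $p=2$ and for $s=1$. Later work gives further asymptotic estimates [12, 16] and global compactness [5]. In the borderline case $sp=n$, the sharp exponential inequality was recently obtained by Le and Wei [11]. To our knowledge, neither formula (3) nor the classification of the solutions of (2) had been decided for any $p\neq 2$.

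### New results

**Theorem 1.** *Fix $n\ge1$ and $\sigma\in(0,n)$, and let $s=\sigma/p$. For every $a\in(1,2)$ there are $b\in(a,2)$ and $p_0$ such that, for all $p\ge p_0$, equation (2) has a radial nonincreasing solution with $a\le J(u)\le b$.*

*Consequently, for every $N$ and all sufficiently large $p$, equation (2) has at least $N$ radial solutions with pairwise distinct energies. None of them is an extremal of (1), and no two are related by translation and dilation.*

The second assertion follows from the first by choosing $a_1<b_1<a_2<b_2<\cdots$. All these solutions have less than twice the ground-state energy.

**Theorem 2.** *Let $n\geq 1$, $0<s<1$, $p>1$, $sp<n$ and $p\ne2$. No positive multiple of the function (3) solves (2). In particular, (3) is not an extremal of (1).*

**Theorem 3.** *Fix $n$ and $\sigma$. As $p\to\infty$,*
$$S=(\Sigma+o(1))\,\Lambda_p,\qquad \Lambda_p=\frac{2\omega_n^{1+\theta}}{\theta}\Big(\frac p\theta\Big)^{\theta/2}\,\frac{\Gamma(p+1)\Gamma(q-p+1)}{\Gamma(q+1)} .$$
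*Here $\omega_n$ is the volume of the unit ball, and $\Sigma\in(0,\infty)$, defined in (7), depends only on $\theta$.*

*Moreover, let $U_k\ge0$ be extremals for exponents $p_k\to\infty$. After passing to a subsequence and multiplying each $U_k$ by a positive constant, there are $\pi_j>0$ with $\sum_{j\ge0}\pi_j=1$ such that*
$$\frac{\int\varphi(U_k)\,U_k^{q_k}}{\int U_k^{q_k}}\longrightarrow\sum_{j\ge0}\pi_j\,\varphi(\theta^j)\qquad\text{for all bounded continuous }\varphi .$$

The threshold $p_0$ in Theorem 1 is not explicit. We do not decide whether the extremals themselves are unique up to symmetries.

### Method

We describe a radial function by a probability density $f$ in a logarithmic height variable. For large $p$, the Sobolev quotient is governed by $\int (G*f)f^{-\theta}$, where $G$ is close to a standard Gaussian centred at a distant point $L$. Mass near $x$ forces mass near $x+L$, and bounded energy forces concentration near arithmetic progressions of step $L$.

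So the problem behaves like a lattice problem, despite its continuous dilation symmetry. Two distant bubbles of equal mass can have $J$ bounded away from $2$ from below only if they lie on the same progression. They therefore cannot be slid together at such a level, and a winding-number argument turns this obstruction into critical values.

The mechanism resembles Peierls–Nabarro pinning and the multibump theory of periodic problems [18]. We also use the concentration-compactness idea of Lions [15].

We use the following standard facts.

* $(\mathcal D,[\,\cdot\,])$ is a uniformly convex Banach space, and (1) holds with $S>0$ (see [4]).
* The symmetric decreasing rearrangement $u^*$ of $|u|$ satisfies $[u^*]\le[u]$ (see [3, 10]) and $\int uv\le\int u^*v^*$.
* The Brezis–Lieb lemma [6]: if $g_k$ is bounded in $L^r$ and $g_k\to g$ a.e., then $\|g_k\|_r^r-\|g_k-g\|_r^r\to\|g\|_r^r$.

## 2. Proof of Theorem 2

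Suppose that $U\in\mathcal D$ and $AU=c_0U^{q-1}$ with $c_0>0$. Put $m=(n-\sigma)/p$ and $U_\varepsilon=(\varepsilon+|x|^{p'})^{-m}$. By scaling, $AU_\varepsilon=c_0\varepsilon^sU_\varepsilon^{q-1}$ for $\varepsilon>0$.

Fix a nonzero radial $\varphi\ge0$ in $C_c^\infty(\{2<|x|<3\})$. For $0\le\varepsilon<1$ and $0<|x|<|y|$, set
$$\delta_\varepsilon=U_\varepsilon(x)-U_\varepsilon(y)=m\int_{|x|^{p'}}^{|y|^{p'}}(\varepsilon+t)^{-m-1}dt,$$
$$I(\varepsilon)=2\iint_{|x|<|y|}\delta_\varepsilon^{p-1}\,\frac{\varphi(x)-\varphi(y)}{|x-y|^{n+\sigma}}\,dx\,dy .$$
The equation gives
$$I(\varepsilon)=c_0\varepsilon^s\int U_\varepsilon^{q-1}\varphi\asymp\varepsilon^s\qquad(0<\varepsilon<1). \tag{4}$$

The integral $I(0)$ converges absolutely. Indeed, for $|x|\ge1$ we have $\delta_0\le C\min(1,|x-y|)$. For $|x|<1$ we have $\delta_0^{p-1}\le|x|^{\sigma-n}$, and only $y\in\operatorname{supp}\varphi$ contributes.

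Since $(1+\varepsilon|x|^{-p'})^{-m-1}\delta_0\le\delta_\varepsilon\le\delta_0$, we have
$$0\le\delta_0^{p-1}-\delta_\varepsilon^{p-1}\le C\delta_0^{p-1}\min(1,\varepsilon|x|^{-p'}).$$
Hence $I(0)=\lim_{\varepsilon\to0}I(\varepsilon)=0$. Subtracting $I(0)$ gives
$$I(\varepsilon)=O(\varepsilon)+B(\varepsilon),\qquad B(\varepsilon)=2\int_{|x|<1}\int\big(\delta_0^{p-1}-\delta_\varepsilon^{p-1}\big)\frac{\varphi(y)}{|x-y|^{n+\sigma}}\,dy\,dx .$$
Note that $\sigma/p'=s(p-1)$.

If $p>2$, choose $\tau$ with $s<\tau<\min(1,s(p-1))$. Then
$$0\le B(\varepsilon)\le C\int_0^1r^{\sigma-1}(\varepsilon r^{-p'})^\tau dr\le C\varepsilon^\tau,$$
which contradicts (4).

If $p<2$, consider the points with $X:=|x|^{p'}<\varepsilon$. The range $X<t<2X$ in the formula for $\delta_\varepsilon$ gives $\delta_0-\delta_\varepsilon\ge cX^{-m}$, while $\delta_0\le X^{-m}$. Hence $\delta_0^{p-1}-\delta_\varepsilon^{p-1}\ge c|x|^{\sigma-n}$ at these points, and $B(\varepsilon)\ge c\varepsilon^{s(p-1)}$. This also contradicts (4). ∎

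## 3. Reduction to one dimension

From now on $n$ and $\sigma$ are fixed and $p>\sigma+2$ is large. We use the conventions $0^{-\theta}=\infty$ and $0\cdot\infty=0$.

Let $\mathcal C$ be the set of nonzero, nonnegative, radial nonincreasing functions in $L^q$, with the $L^q$ topology. By rearrangement, $\inf_{\mathcal C}J=1$. Put $w=\sqrt{p/\theta}$, and for $u\in\mathcal C$ define
$$f_u(x)=\|u\|_q^{-q}\,we^{-wx}\,\big|\{u>e^{-wx/q}\}\big|,\qquad x\in\mathbb R .$$
By the layer-cake formula, $f_u$ is a probability density. It is positive exactly on an interval $(x_0,\infty)$ with $x_0\geq-\infty$. Multiplying $u$ by a positive constant translates $f_u$.

If $\|u\|_q=\|v\|_q=1$, then $\|f_u-f_v\|_1=\|u^q-v^q\|_1$, because the level sets are concentric balls. So $u\mapsto f_u$ is continuous into $L^1$, and its restriction to the unit sphere is a homeomorphism onto its image.

Call a probability density $f$ *admissible* if it is positive and continuous and $e^{wx/2}f(x)$ is nondecreasing. Every admissible $f$ equals $f_u$ for a unique $u\in\mathcal C$ with $\|u\|_q=1$: the formula for $f_u$ prescribes the distribution function of $u$.

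For $h>0$ let
$$g(h)=(1-e^{-h/q})^{p-2}e^{-(\theta+1/q)h}.$$
Define kernels that vanish for $x\le0$ and, for $x>0$, are given by
$$G_p(x)=\frac{w\,g(wx)}{\int_0^\infty g},\qquad G_p^+(x)=\big(1-e^{-wx/(2n)}\big)^{-\sigma}G_p(x).$$
Set
$$E_p(f)=\int(G_p*f)f^{-\theta},\qquad E_p^+(f)=\int(G_p^+*f)f^{-\theta}.$$
Both functionals are subadditive and homogeneous of degree $1-\theta$.

**Lemma 4.** *For $u\in\mathcal C$,*
$$[u]^p/\|u\|_q^p\ \ge\ \Lambda_pE_p(f_u)\ \ge\ \Lambda_p\|f_u\|_\infty^{-\theta}. \tag{5}$$
*If $f_u$ is admissible, then $[u]^p/\|u\|_q^p\le\Lambda_pE_p^+(f_u)$.*

*Proof.* Assume $\|u\|_q=1$, and let $V(\lambda)=|\{u>\lambda\}|$. Writing the $p$-th power of a difference as a double integral over levels gives
$$[u]^p=2p(p-1)\iint_{0<\lambda'<\lambda}(\lambda-\lambda')^{p-2}\int_{|X|<r}\int_{|Y|>r'}\frac{dY\,dX}{|X-Y|^{n+\sigma}}\;d\lambda\,d\lambda',$$
where $\omega_nr^n=V(\lambda)$ and $\omega_n(r')^n=V(\lambda')$.

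The $Y$-integral is at least the integral over $\{|Y-X|>r'\}$, since the kernel is radially decreasing. It is at most the integral over $\{|Y-X|>r'-r\}$. Therefore the $(X,Y)$-integral equals
$$\theta^{-1}\omega_n^{1+\theta}\,V(\lambda)V(\lambda')^{-\theta}$$
times a factor between $1$ and $(1-r/r')^{-\sigma}$.

Substitute $\lambda=e^{-wy/q}$ and $\lambda'=e^{-wx/q}$, and put $h=w(x-y)$. Then
$$(\lambda-\lambda')^{p-2}V(\lambda)V(\lambda')^{-\theta}\,d\lambda\,d\lambda'=w^{1+\theta}q^{-2}g(h)f_u(y)f_u(x)^{-\theta}\,dx\,dy .$$
Since $\int_0^\infty g=q\,\Gamma(p-1)\Gamma(q-p+1)/\Gamma(q)$, this proves the first inequality in (5). The second follows from $\int G_p*f_u=1$.

If $f_u$ is admissible, then $(r/r')^n=e^{-h}f_u(y)/f_u(x)\le e^{-h/2}$. This gives the upper bound. ∎

The function $g$ has its maximum at $h_p=q\log\big(1+\frac{p-2}{\theta q+1}\big)$. Put $L=L_p=h_p/w$. Then
$$L\to\infty,\qquad wL/q\to\log(1/\theta)\qquad(p\to\infty). \tag{6}$$
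Let $K_p=G_p(L+\cdot)$, $K_p^+=G_p^+(L+\cdot)$ and $\gamma(x)=(2\pi)^{-1/2}e^{-x^2/2}$.

**Lemma 5.** *Both $K_p$ and $K_p^+$ converge uniformly to $\gamma$. For large $p$ we have $K_p\le K_p^+\le Ce^{-|x|}$, with $C$ independent of $p$.*

*Proof.* The function $\psi(x)=\log g(h_p+wx)$ is concave and $\psi'(0)=0$. With $h=h_p+wx$,
$$\psi''(x)=-\frac{w^2(p-2)}{q^2}\,\frac{e^{h/q}}{(e^{h/q}-1)^2}\longrightarrow-1$$
locally uniformly in $x$. By concavity, $\psi(x)-\psi(0)\le2-|x|$ for large $p$. Dominated convergence now gives the assertions for $K_p$.

The extra factor in $K_p^+$ is $(1-e^{-h/(2n)})^{-\sigma}$. It tends to $1$ locally uniformly in $x$ and is bounded for $h\ge1$. For $0<h<1$ it is at most $Ch^{-\sigma}$, while $g(h)\le Ch^\sigma g(1)$ because $p-2\ge\sigma$. The assertions for $K_p^+$ follow. ∎

## 4. The limit problem

A *chain* is a sequence $\mu=(\mu_j)_{j\in\mathbb Z}$ of nonnegative measures on $\mathbb R$ with finite total mass $|\mu|=\sum_j|\mu_j|$. Let $m_j$ be the density of the absolutely continuous part of $\mu_j$. Define
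$$e_j=\int(\gamma*\mu_j)\,m_{j+1}^{-\theta}\,dx,\qquad E(\mu)=\sum_je_j,\qquad\Sigma=\inf_{|\mu|=1}E(\mu). \tag{7}$$
The functional $E$ is subadditive and homogeneous of degree $1-\theta$. The example $m_j=e^{-|j|-|x|}$ shows that $\Sigma<\infty$.

Let $I_l=[l,l+1)$. Jensen's inequality gives $\int_{I_l}m_j^{-\theta}\ge\mu_j(I_l)^{-\theta}$. Hence
$$e_j\ge\gamma(1)\sum_l\mu_j(I_l)\,\mu_{j+1}(I_l)^{-\theta}\ge\gamma(1)\,|\mu_j|\,|\mu_{j+1}|^{-\theta}. \tag{8}$$
In particular, if $E(\mu)<\infty$ and $\mu_j\ne0$, then $\mu_{j+1}\ne0$.

For a bounded sequence $a_j\ge0$, Young's inequality gives
$$a_j^{1-\theta}\le(1-\theta)a_ja_{j+1}^{-\theta}+\theta a_{j+1}^{1-\theta}.$$
Iterating this and summing over $j$ yields $\sum a_j^{1-\theta}\le\sum a_ja_{j+1}^{-\theta}$. Therefore
$$\gamma(1)\sum_{j,l}\mu_j(I_l)^{1-\theta}\le E(\mu), \tag{9}$$
and so $\Sigma\ge\gamma(1)>0$.

The next lemma says that a nearly optimal chain must begin abruptly. This is the source of the pinning.

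**Lemma 6.** *There is $\varepsilon_0\in(0,\frac14)$ with the following property. If $|\mu|=1$ and a partial sum $\varepsilon=\sum_{j<j_0}|\mu_j|$ lies in $(0,\varepsilon_0]$, then $E(\mu)>\Sigma+\varepsilon$.*

*Proof.* Take $j_0=0$ and suppose that $E(\mu)\le\Sigma+\varepsilon$. Put $P=\gamma*m_1^{-\theta}$ and $P_*=\inf P$. Then $e_0=\int P\,d\mu_0$, and $P_*<\infty$ because $\mu_0\ne0$.

Delete all $\mu_j$ with $j<0$, and replace $\mu_0$ by a point mass $|\mu_0|\delta_z$. The new chain has mass $1-\varepsilon$, so its energy is at least $\Sigma(1-\varepsilon)$. Taking the infimum over $z$, we obtain
$$\sum_{j<0}e_j+\int(P-P_*)\,d\mu_0\le(\Sigma+1)\varepsilon. \tag{10}$$

By (8) and (10), $\sum_{j\le-2}|\mu_j|\le C\varepsilon^{1+\theta}$. So $|\mu_{-1}|\ge\varepsilon/2$ if $\varepsilon_0$ is small. Since $e_{-1}=\int(\gamma*m_0^{-\theta})\,d\mu_{-1}$, there is a point where $\gamma*m_0^{-\theta}\le2\Sigma+2$. Translate all the measures so that this point is $0$. Jensen's inequality then gives, for every positive integer $R$,
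$$\mu_0(I_l)\ge c_R:=\Big(\frac{\gamma(R)}{2\Sigma+2}\Big)^{1/\theta}\qquad(0\le l<R).$$
In particular $P_*\le e_0/|\mu_0|\le C_1:=(\Sigma+1)/c_1$.

Suppose that $(\Sigma+1)\varepsilon<c_R$. By (10), each of these $R$ intervals contains a point where $P\le C_1+1$. By Jensen's inequality again,
$$\mu_1(I_l)\ge c':=\Big(\frac{\gamma(1)}{C_1+1}\Big)^{1/\theta}\qquad(0\le l<R).$$
The constant $c'$ does not depend on $R$. Choosing $R>1/c'$ and then $\varepsilon_0<c_R/(\Sigma+1)$ contradicts $|\mu_1|\le1$. ∎

## 5. Passage to the limit

Define the *comb*
$$W(z,R)=\bigcup_{j\in\mathbb Z,\ |j|\le R}\big(z+jL+[-R,R]\big).$$
Along a sequence $p_k$ we write $L_k=L_{p_k}$, and combs are formed with $L_k$.

**Proposition 7.** *Let $p_k\to\infty$, and let $f_k$ be probability densities with $E_{p_k}(f_k)$ bounded. Along a subsequence there are at most countably many nonzero chains $\mu^i$, with masses $M_i$, and real sequences $(z_k^i)_k$, such that:*

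1. *$f_k(z_k^i+jL_k+\cdot)\to\mu_j^i$ vaguely, for all $i$ and $j$;*
2. *$|z_k^i-z_k^{i'}-jL_k|\to\infty$ for all $i\ne i'$ and $j\in\mathbb Z$;*
3. *$\sum_iM_i=1$;*
4. *$\Sigma\sum_iM_i^{1-\theta}\le\sum_iE(\mu^i)\le\liminf_k E_{p_k}(f_k)$.*

By (1) of the proposition, the $f_k$-mass of $W(z_k^i,R)$ tends to $M_i$ as first $k\to\infty$ and then $R\to\infty$, and its $j$-th tooth contributes $|\mu_j^i|$. For fixed $R$, the combs of two different chains are eventually disjoint.

*Proof.* By Lemma 5 and Jensen's inequality,
$$E_{p_k}(f_k)\ge c\sum_l\Big(\int_{I_l}f_k\Big)\Big(\int_{I_l+L_k}f_k\Big)^{-\theta}.$$
At most $N$ indices $l$ satisfy $\int_{I_l+L_k}f_k\ge1/N$. The intervals $I_l$ with the other indices carry total mass at most $CN^{-\theta}$. So the $N$ heaviest intervals $I_l$ carry mass at least $1-CN^{-\theta}$.

Let $z_k^i$ be the left endpoint of the $i$-th heaviest interval. By a diagonal argument, we may assume that all the vague limits in assertion 1 exist, and that each sequence $|z_k^i-z_k^{i'}-jL_k|$ is bounded or tends to infinity. Call $i$ and $i'$ equivalent if this sequence is bounded for some $j$, and keep one index from each class. This gives assertion 2, and hence $\sum M_i\le1$.

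For each $N$, the $N$ heaviest intervals are covered by finitely many of the retained combs, with $R$ independent of $k$. Hence $\sum M_i\ge1-CN^{-\theta}$, which gives assertion 3. Discard the zero chains.

The first inequality in assertion 4 follows from homogeneity. For the second, fix $i,j$ with $\mu_j^i\ne0$. By Lemma 5,
$$(G_{p_k}*f_k)\big(z_k^i+(j+1)L_k+\cdot\big)\to\gamma*\mu_j^i\quad\text{locally uniformly.} \tag{11}$$
Let $I$ be a compact interval. By Jensen's inequality, the contribution of $z_k^i+(j+1)L_k+I$ to $E_{p_k}(f_k)$ has lower limit at least
$$|I|\,\inf_I(\gamma*\mu_j^i)\,\big(\mu_{j+1}^i(I)/|I|\big)^{-\theta}.$$
Sum over a partition of $[-R,R]$ and let the mesh tend to zero. Lebesgue's differentiation theorem and Fatou's lemma give the lower bound $\int_{-R}^R(\gamma*\mu_j^i)(m_{j+1}^i)^{-\theta}$. Any finitely many teeth are eventually disjoint, so these bounds can be added. ∎

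**Proposition 8.** *There are admissible densities $F_p$ with $E_p^+(F_p)\to\Sigma$. Moreover $S/\Lambda_p\to\Sigma$.*

*Proof.* Let $\mu$ be a chain with mass $1$ and finite energy. Define
$$Q_j=\sum_{i}e^{-|j-i|}\,\big(e^{-|\cdot|/2}*\mu_i\big).$$
We have $Q_j(x)\le C\sum_{i,l}e^{-|j-i|-|x-l|/2}\mu_i(I_l)$. By (9) and the subadditivity of $t^{1-\theta}$, it follows that $\sum_j\int Q_j^{1-\theta}<\infty$. Also $e^{-|\cdot|}*Q_j\le CQ_{j+1}$, so $E(Q)<\infty$.

For $\delta,\varepsilon\in(0,1)$ put
$$\rho_\delta=\frac{e^{-|\cdot|/\delta}}{2\delta},\qquad \phi_j=\rho_\delta*\mu_j+\varepsilon Q_j,\qquad F=\sum_j\phi_j(\cdot-jL).$$
Then $1\le\int F<\infty$, and $\log F$ is Lipschitz with constant $1/\delta$. So $F/\int F$ is admissible for large $p$, and
$$E_p^+\Big(F\Big/\!\int F\Big)\le E_p^+(F)\le\sum_j\int(K_p^+*\phi_j)\,\phi_{j+1}^{-\theta}.$$

By Lemma 5, $K_p^+*\phi_j\le CQ_{j+1}$ uniformly in $p$ and $\delta$. The integrands are therefore dominated by $C\varepsilon^{-\theta}Q_{j+1}^{1-\theta}$. Let $p\to\infty$ and then $\delta\to0$, and use that $\rho_\delta*\mu_j\to m_j$ a.e. The right-hand side converges to
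$$E(\mu+\varepsilon Q)\le E(\mu)+\varepsilon^{1-\theta}E(Q).$$

Let $\Sigma_p^+$ be the infimum of $E_p^+$ over admissible densities. Since $\mu$ and $\varepsilon$ are arbitrary, $\limsup\Sigma_p^+\le\Sigma$. Lemma 4 gives $S/\Lambda_p\le\Sigma_p^+$. Finally, apply (5) and Proposition 7 to almost extremal functions in $\mathcal C$. Since $\sum M_i^{1-\theta}\ge1$, this gives $\liminf S/\Lambda_p\ge\Sigma$. ∎

Now let $p_k\to\infty$ and $u_k\in\mathcal C$, with $J(u_k)$ bounded. Combining (5) with Propositions 7 and 8, the chains of $f_{u_k}$ satisfy
$$\big(\max_iM_i\big)^{-\theta}\le\sum_iM_i^{1-\theta}\le\frac1\Sigma\sum_iE(\mu^i)\le\liminf_kJ(u_k)^\theta. \tag{12}$$

**Proof of Theorem 3.** The asymptotic formula for $S$ is part of Proposition 8.

For the second assertion, we may assume by rearrangement that $U_k\in\mathcal C$. By (12) there is a single chain $\mu$, and $E(\mu)=\Sigma$. By Lemma 6 it has a first nonzero entry, which we index by $0$. By (8), $\pi_j:=|\mu_j|>0$ for all $j\ge0$. Multiply $U_k$ by a constant so that the corresponding $z_k$ is $0$.

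Let $X_k$ be a random point of $\mathbb R^n$ with density proportional to $U_k^{q_k}$. Let $Z$ be an independent standard exponential variable. A direct computation shows that
$$Y_k=\big(Z-q_k\log U_k(X_k)\big)/w_k$$
has density $f_{U_k}$. By Proposition 7, the law of $Y_k/L_k$ converges to $\sum\pi_j\delta_j$. By (6), the law of $U_k(X_k)$ converges to $\sum\pi_j\delta_{\theta^j}$. ∎

## 6. A deformation lemma

In this section $p$ is fixed. We deform by nonlinear inverse iteration, which preserves $\mathcal C$.

**Lemma 9.** *Let $1<a<b<2$, and suppose that (2) has no solution in $\mathcal C$ with $a\le J\le b$. Let $(u_t)_{0\le t\le1}$ be a continuous path in $\mathcal C$ with $J(u_t)\le\bar J(t)$, where $\bar J$ is continuous, $\bar J\le b$, and $\bar J(0),\bar J(1)\le a$.*

*Then there is a continuous map $H:[0,1]^2\to\mathcal C$ such that $H(t,0)$ is a positive multiple of $u_t$, $J\circ H\le b$ everywhere, and $J\circ H\le a$ on the other three sides of the square.*

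*Proof.* Put
$$X^h=\{u\in\mathcal C:\ [u]\le1,\ \|u\|_q^p\ge(Sh^\theta)^{-1}\}.$$
Then $J\le h$ on $X^h$.

For $u\in X^b$ let $N_u(v)=\|u\|_q^{1-q}\int u^{q-1}v$, and let $Tu$ be the maximizer of $N_u$ on the unit ball of $\mathcal D$. By uniform convexity, $Tu$ is unique and depends continuously on $u\in L^q$. By rearrangement, $Tu\in\mathcal C$. Moreover,
$$[Tu]=1,\qquad N_u=N_u(Tu)\,A(Tu).$$
Every $v$ on the segment from $u$ to $Tu$ satisfies $\|v\|_q\ge N_u(v)\ge\|u\|_q$. So this segment stays in every $X^h$ that contains $u$.

*Claim.* There is $\delta>0$ such that $\|Tu\|_q\ge\|u\|_q+\delta$ on $X^b\setminus X^a$.

Suppose not. Then there are $u_k\in X^b\setminus X^a$ such that $\|u_k\|_q$ and $\|Tu_k\|_q$ have a common limit $\rho$, with $\rho^{-p}=Sh^\theta$ and $h\in[a,b]$. Since $N_{u_k}(u_k+Tu_k)\to2\rho$, the uniform convexity of $L^q$ gives $\|Tu_k-u_k\|_q\to0$. So $v_k=\rho^{-1/\theta}Tu_k$ satisfies
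$$Av_k-v_k^{q-1}\to0\ \text{ in }\mathcal D^*,\qquad[v_k]^p=hS^{1/\theta},\qquad\|v_k\|_q^q\to hS^{1/\theta}.$$

By (5), $\sup_\lambda\lambda^q|\{v_k>\lambda\}|$ is bounded away from zero. After dilations we may assume that $|\{v_k>1\}|\ge c>0$. We also have $v_k\le C|x|^{-n/q}$. By Helly's theorem, a subsequence converges a.e. to some $v\in\mathcal C\cap\mathcal D$.

Bounded sequences in $L^{p'}$ or $L^{q'}$ that converge a.e. also converge weakly. Hence $Av=v^{q-1}$. If $v$ vanished outside a ball, a nonzero nonnegative test function $\varphi$ supported there would give $\langle Av,\varphi\rangle<0=\int v^{q-1}\varphi$. So $v>0$, and $v$ solves (2).

By the Brezis–Lieb lemma, both $[v_k-v]^p$ and $\|v_k-v\|_q^q$ tend to $(h-J(v))S^{1/\theta}$. By (1), either $h-J(v)=0$ or $h-J(v)\ge1$. The second case is impossible, because $h<2$ and $J(v)\ge1$. Thus $J(v)=h\in[a,b]$, contrary to the hypothesis. This proves the claim.

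The claim implies $T^M(X^b)\subset X^a$ for some integer $M$. Put
$$\tilde u_t=(S\bar J(t)^\theta)^{-1/p}\,u_t/\|u_t\|_q\in X^{\bar J(t)},$$
and let $H(t,\cdot)$ traverse the polygonal path $\tilde u_t,T\tilde u_t,\dots,T^M\tilde u_t$. ∎

## 7. Two distant bubbles

Put $\kappa=\varepsilon_0/4$. For $u\in\mathcal C$ let $\Phi(x)=\int_{-\infty}^xf_u$, and define $\alpha<\beta$ by
$$\Phi(\alpha)=\kappa,\qquad\Phi(\beta)=\tfrac12+\kappa .$$
Set
$$d(u)=\frac{\beta-\alpha}L,\qquad\xi(u)=\Phi\Big(\frac{\alpha+\beta}2\Big)-\frac12,\qquad\zeta(u)=\frac12\int\cos\frac{2\pi(x-\alpha)}L\,f_u(x)\,dx .$$
These three functions are continuous on $\mathcal C$, since $\Phi$ is strictly increasing wherever it is positive. They do not change when $u$ is multiplied by a positive constant.

For two distant bubbles, $d$ measures their distance and $\xi$ measures the imbalance of their masses. When $d$ is a half-integer, $\zeta$ gives a second measurement of this imbalance.

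**Lemma 10.** *Let $1<a<2$. There are $\eta\in(0,\kappa/10)$ and $R_0$ with the following property. If $p\ge R_0$, $u\in\mathcal C$, $J(u)\le2$, $d(u)\ge R_0$ and $|\xi(u)|\le\eta$, then:*

(i) *$J(u)>a$;*

(ii) *each of $W(\alpha,R_0)$ and $W(\beta,R_0)$ has $f_u$-mass greater than $\frac13$;*

(iii) *if $d(u)\in\mathbb Z+\frac12$, then $|\zeta(u)-\xi(u)|<\eta/2$.*

*Proof.* We fix $\eta$ small, depending only on $a$ and $\theta$, as specified below. Consider sequences with $p_k\to\infty$, $d(u_k)\to\infty$, $J(u_k)\le2$ and $|\xi(u_k)|\le\eta$. Arguing by contradiction, it suffices to prove (i)–(iii) along a subsequence, with some fixed $R_0$ in (ii). Apply Proposition 7 to $f_{u_k}$, and let $c_k=(\alpha_k+\beta_k)/2$.

*Step 1: no chain is heavy.* A set of diameter $O(L_k)$ is eventually contained in one of the intervals $(-\infty,c_k)$, $(\alpha_k,\beta_k)$, $(c_k,\infty)$. So it has mass at most $\frac12+\eta$. In particular, every $M_i\le\frac12+\eta$. By (12), $\liminf J(u_k)\ge(\frac12+\eta)^{-1}$. This exceeds $a$ when $\eta$ is small, which proves (i).

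*Step 2: there are two main chains.* Since $(\frac12+\eta)^{-\theta}\ge2^\theta-4\eta$, (12) gives
$$\sum_iM_i\Big(M_i^{-\theta}-(\tfrac12+\eta)^{-\theta}\Big)\le4\eta,\qquad\sum_i\Big(E(\mu^i)-\Sigma M_i^{1-\theta}\Big)\le4\Sigma\eta. \tag{13}$$
All terms in both sums are nonnegative.

Let $r$ be the total mass of the chains with $M_i\le\frac25$. If $r>0$, the first inequality gives
$$r\big(\min(r,\tfrac25)^{-\theta}-2^\theta\big)\le4\eta .$$
This implies first $r\le C\eta$ and then $r^{1-\theta}\le C\eta$. So $r\le\eta/4$ when $\eta$ is small. It follows that exactly two chains, say $\mu^1$ and $\mu^2$, have mass greater than $\frac25$. They satisfy $M_1+M_2=1-r$ and $|M_i-\frac12|\le2\eta$.

By the second inequality in (13),
$$E(\mu^i/M_i)\le\Sigma+10\Sigma\eta<\Sigma+\kappa\qquad(i=1,2)$$
when $\eta$ is small. By Lemma 6, no partial sum of the masses of $\mu^i/M_i$ lies in $[\kappa,4\kappa]$. Shifting $z_k^i$ by a fixed multiple of $L_k$, we may therefore assume
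$$\sum_{j<0}|\mu_j^i|<\tfrac35\kappa,\qquad\sum_{j\le0}|\mu_j^i|>\tfrac85\kappa\qquad(i=1,2). \tag{14}$$

*Step 3: $\alpha_k$ and $\beta_k$ locate the main chains.* Since $M_1+M_2>\frac12+\eta$, Step 1 shows that $|z_k^2-z_k^1|/L_k\to\infty$. We may assume $z_k^1<z_k^2$. By (14), with $o(1)\to0$ as $R\to\infty$,
$$\limsup_k\Phi_k(z_k^1-R)\le\tfrac35\kappa+r+o(1),\qquad\liminf_k\Phi_k(z_k^1+R)\ge\tfrac85\kappa-o(1).$$
The same bounds hold at $z_k^2$, with $M_1$ added to both right-hand sides. Since $r\le\kappa/40$ and $|M_1-\frac12|\le\kappa/5$, the sequences $\alpha_k-z_k^1$ and $\beta_k-z_k^2$ are bounded. This proves (ii).

It also shows that $c_k$ eventually separates the combs of the two main chains. So all limit points of $\xi(u_k)$ lie in $[M_1-\frac12,\,M_1-\frac12+r]$.

If $d(u_k)\in\mathbb Z+\frac12$, then the cosine in $\zeta$ tends uniformly to $1$ on $W(z_k^1,R)$ and to $-1$ on $W(z_k^2,R)$. So all limit points of $\zeta(u_k)$ lie within $r/2$ of $(M_1-M_2)/2$. This is the same interval as for $\xi(u_k)$. Its length is $r\le\eta/4$, which proves (iii). ∎

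**Lemma 11.** *Let $\eta$ and $R_0$ be as in Lemma 10. Let $1<b<2$, and let $d_0\ge R_0$ belong to $\mathbb Z+\frac12$. For all large $p$, every $u\in\mathcal C$ with $J(u)\le b$, $d(u)=d_0$ and $|\xi(u)|\le\eta$ satisfies $\zeta(u)\ne0$.*

*Proof.* Suppose that $u_k$ are counterexamples with $p_k\to\infty$. By (12), along a subsequence some chain has mass at least $1/b>\frac12$. So there are $R$ and $M>\frac12$ such that a comb $W(z_k,R)$ eventually has mass at least $M$.

The combs $W(\alpha_k,R_0)$ and $W(\beta_k,R_0)$ are eventually disjoint, because $d_0$ is a half-integer. By Lemma 10 their total mass exceeds $\frac23$. Hence $W(z_k,R)$ meets one of them.

Therefore, on all of $W(z_k,R)$, the cosine in $\zeta$ is within $o(1)$ of a single value, either $1$ or $-1$. This gives $2|\zeta(u_k)|\ge M-(1-M)-o(1)>0$, a contradiction. ∎

## 8. Proof of Theorem 1

Suppose that the first assertion fails for some $a\in(1,2)$. Then there are $p_k\to\infty$ such that, for $p=p_k$, equation (2) has no solution in $\mathcal C$ with
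$$a\le J\le2-1/k. \tag{15}$$
Fix $\eta$ and $R_0$ as in Lemma 10. We often omit the index $k$.

**Step 1: a path between two distant bubbles.** Let $F=F_{p_k}$ be as in Proposition 8. Since $E_p\le E_p^+$, Proposition 7 yields, along a subsequence, a single chain $\mu$ of mass $1$. Translate $F$ so that $z_k=0$ and $\mu_0\ne0$. By (8), $\mu_j\ne0$ for all $j\ge0$.

Choose $R\ge R_0$ such that $\int_{|x|>RL}F<\eta$ for all large $k$. Fix $d_0\in\mathbb Z+\frac12$ with $d_0\ge4R$, and fix an integer $\ell>d_0+2R$. The densities
$$f_t=tF+(1-t)F(\cdot-\ell L),\qquad0\le t\le1,$$
are admissible. Let $u_t$ be the corresponding continuous path in $\mathcal C$.

**Step 2: the path stays uniformly below level 2.** Write $f'=tF$ and $f''=(1-t)F(\cdot-\ell L)$. Then
$$E_p^+(f')+E_p^+(f'')-E_p^+(f_t)\ge\int(G_p^+*f')\big((f')^{-\theta}-(f'+f'')^{-\theta}\big)\ge0. \tag{16}$$

Let $t\in[\frac13,\frac23]$ and $I=(\ell+1)L+[0,1]$. In this step, constants may depend on $\mu$ and $\ell$, but not on $k$ or $t$. Since $\mu_\ell$ and $\mu_0$ are nonzero, (11) shows that $G_p^+*f'\ge c$ and $G_p^+*f''\ge c$ on $I$ for large $k$. The second bound gives $\int_I(f'')^{-\theta}\le C$. Also $\int_If'\le1$.

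By Chebyshev's inequality, $f'\le4$ and $f''\ge c'>0$ on a subset of $I$ of measure at least $\frac12$. So the integral in (16) is at least some $c''>0$. Consequently, for all $t\in[0,1]$,
$$E_p^+(f_t)\le\big(t^{1-\theta}+(1-t)^{1-\theta}\big)E_p^+(F)-c''\,\mathbf 1_{[1/3,2/3]}(t).$$

The function $t^{1-\theta}+(1-t)^{1-\theta}$ attains its maximum $2^\theta$ only at $t=\frac12$. By Lemma 4 and Proposition 8, there is therefore $b\in(a,2)$, independent of $k$, such that for large $k$
$$J(u_t)\le\bar J(t):=\min\Big\{b,\ a\big(t^{1-\theta}+(1-t)^{1-\theta}\big)^{1/\theta}\Big\}.$$

Now fix $k$ so large that this bound holds, that $b\le2-1/k$, and that Lemmas 10 and 11 apply. By (15), Lemma 9 provides a map $H$ for this path.

**Step 3: $d$ and $\xi$ along the path.** The distribution function $\Phi_t$ of $f_t$ satisfies
$$\Phi_t(-RL)<\eta,\qquad|\Phi_t-t|<\eta\ \text{ on }[RL,(\ell-R)L],\qquad\Phi_t((\ell+R)L)>1-\eta .$$
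So $\alpha$ and $\beta$ lie in $[-RL,(\ell+R)L]$. If $d(u_t)\ge d_0$, their midpoint lies in $[RL,(\ell-R)L]$, and then $|\xi(u_t)-(t-\frac12)|<\eta$.

Put $t_\pm=\frac12\pm2\eta$. Whenever $d(u_t)\ge d_0$, we have
$$\xi(u_t)<-\eta\ \text{ if }t\le t_-,\qquad\xi(u_t)>\eta\ \text{ if }t\ge t_+. \tag{17}$$
For $t\in[t_-,t_+]$ we have $\Phi_t(RL)>\kappa$ and $\Phi_t((\ell-R)L)<\frac12+\kappa$. Hence
$$d(u_t)\ge\ell-2R>d_0\qquad(t_-\le t\le t_+). \tag{18}$$

**Step 4: the winding number.** Let $\vartheta:\mathbb R\to[0,1]$ be continuous, equal to $1$ on $[-\eta/2,\eta/2]$ and to $0$ outside $(-\eta,\eta)$. Define a continuous map $\Psi:\mathcal C\to\mathbb C$ by
$$\Psi=d-d_0+\mathrm i\chi,\qquad\chi=\vartheta(\xi)\,\zeta+(1-\vartheta(\xi))\,\xi .$$

We claim that $\Psi\ne0$ on $\{J\le b\}$. Suppose that $J\le b$ and $d=d_0$. There are three cases.

* If $|\xi|\ge\eta$, then $\chi=\xi\ne0$.
* If $\eta/2\le|\xi|\le\eta$, then $|\chi-\xi|<\eta/2$ by Lemma 10(iii), so $\chi\neq0$.
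* If $|\xi|\le\eta/2$, then $\chi=\zeta\ne0$ by Lemma 11.

Next, $\Psi\notin[0,\infty)$ on $\{J\le a\}$. Indeed, if $J\le a$ and $d\ge d_0$, then $|\xi|>\eta$ by Lemma 10(i), so $\chi=\xi\ne0$.

The map $\Psi\circ H$ does not vanish on the square, so it has a continuous argument $\Theta$. Let $\mathcal B$ be the boundary of the square with the segment $(t_-,t_+)\times\{0\}$ removed. By the previous paragraph and (17), $\Psi\circ H$ avoids $[0,\infty)$ on $\mathcal B$. Since $\mathcal B$ is connected, we may normalize $\Theta$ so that $0<\Theta<2\pi$ on $\mathcal B$.

By (17) and (18),
$$\Theta(t_-,0)\in(\tfrac{3\pi}2,2\pi),\qquad\Theta(t_+,0)\in(0,\tfrac\pi2).$$
So $\Theta(t,0)=\pi$ for some $t\in(t_-,t_+)$. At this $t$ we have $d(u_t)<d_0$, which contradicts (18). This proves Theorem 1. ∎

## References

1. A. Alberico, A. Cianchi, L. Pick, L. Slavíková, *Fractional Orlicz–Sobolev embeddings*, J. Math. Pures Appl. 149 (2021).
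2. A. Alberico, A. Cianchi, L. Pick, L. Slavíková, *Fractional Orlicz–Sobolev embeddings into Campanato type spaces*, arXiv preprint, June 2025.
3. F. J. Almgren, E. H. Lieb, *Symmetric decreasing rearrangement is sometimes continuous*, J. Amer. Math. Soc. 2 (1989).
4. L. Brasco, S. Mosconi, M. Squassina, *Optimal decay of extremals for the fractional Sobolev inequality*, Calc. Var. Partial Differential Equations 55 (2016), Art. 23; arXiv:1508.00132.
5. L. Brasco, M. Squassina, Y. Yang, *Global compactness results for nonlocal problems*, arXiv:1603.03597.
6. H. Brezis, E. H. Lieb, *A relation between pointwise convergence of functions and convergence of functionals*, Proc. Amer. Math. Soc. 88 (1983).
7. L. Caffarelli, B. Gidas, J. Spruck, *Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth*, Comm. Pure Appl. Math. 42 (1989).
8. W. Chen, C. Li, B. Ou, *Classification of solutions for an integral equation*, Comm. Pure Appl. Math. 59 (2006).
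9. L. Damascelli, S. Merchán, L. Montoro, B. Sciunzi, *Radial symmetry and applications for a problem involving the $-\Delta_p(\cdot)$ operator and critical nonlinearity in $\mathbb R^N$*, Adv. Math. 265 (2014).
10. R. L. Frank, R. Seiringer, *Non-linear ground state representations and sharp Hardy inequalities*, J. Funct. Anal. 255 (2008).
11. P. L. Le, Z. Wei, *The sharp Trudinger–Moser exponent in Sobolev–Slobodeckij spaces*, arXiv:2611.30915.
12. J. Li, Y. Shen, Z. Wang, *Asymptotic behaviors of solutions to the critical fractional $p$-Laplace equations with Hardy potential*, arXiv:2611.15648.
13. Y. Y. Li, *Remark on some conformally invariant integral equations: the method of moving spheres*, J. Eur. Math. Soc. 6 (2004).
14. E. H. Lieb, *Sharp constants in the Hardy–Littlewood–Sobolev and related inequalities*, Ann. of Math. 118 (1983).
15. P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The locally compact case, part 1*, Ann. Inst. H. Poincaré Anal. Non Linéaire 1 (1984).
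16. S. Marano, S. Mosconi, *Asymptotic for optimizers of the fractional Hardy–Sobolev inequality*, arXiv:1609.01869.
17. B. Sciunzi, *Classification of positive $\mathcal D^{1,p}(\mathbb R^N)$-solutions to the critical $p$-Laplace equation in $\mathbb R^N$*, Adv. Math. 291 (2016).
18. É. Séré, *Existence of infinitely many homoclinic orbits in Hamiltonian systems*, Math. Z. 209 (1992).
19. J. Vétois, *A priori estimates and application to the symmetry of solutions for critical $p$-Laplace equations*, J. Differential Equations 260 (2016).
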